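\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\frakS}{{\mathfrak S}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\demph}[1]{{\sl #1}}

\begin{document}

\title[Schubert vs.\ Schur coefficients without a split 2143]{A positive rule for
 Schubert vs.\ Schur coefficients without a split 2143}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2010]{05E05, 14M15}

\keywords{Littlewood--Richardson rule, Schubert polynomial, vexillary permutation,
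 Pieri formula, Stanley symmetric function, positivity}

\begin{abstract}
 We give a positive counting rule for the product of any vexillary Schubert polynomial
 with any Schur polynomial $s_\lambda(x_1,\dotsc,x_k)$.
 The rule holds more generally whenever the permutation has no $2143$ pattern with two
 entries on each side of position $k$.
 It counts pairs consisting of a chain in the Bruhat order and an Edelman--Greene tableau.
 The proof uses the Pieri formula to reduce to certain projected Richardson varieties,
 whose classes we identify with Stanley symmetric functions.
\end{abstract}

\maketitle

\section*{Introduction}

The Littlewood--Richardson rule multiplies two Schur polynomials by counting tableaux.
Schur polynomials are among the Schubert polynomials $\frakS_w$ of Lascoux and
Sch\"utzenberger~\cite{LS}, whose structure constants are nonnegative because they count
points in intersections of Schubert varieties.
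Finding a counting rule for these constants is an old problem~\cite[Problem~11]{St00}.
Hodges and Yin~\cite{HY} recently showed that a rule exists, in the sense of the complexity
class $\#\mathrm{P}$, if one assumes a strong hardness hypothesis.

The case closest to the classical rule is that in which one factor is a Schur polynomial,
\[
   \frakS_u\cdot s_\lambda(x_1,\dotsc,x_k)\ =\ \sum_w c^w_{u,\lambda}\,\frakS_w\,.
\]
Following Assaf, Bergeron, and Sottile~\cite{ABS}, we call the $c^w_{u,\lambda}$
\demph{Schubert vs.\ Schur coefficients}.
For fixed $u$, $w$, and $k$, they are the Schur coefficients of a symmetric function that
enumerates chains in the $k$-Bruhat order~\cite{BS98,BS02}.
The approach of~\cite{ABS} is to apply a local criterion for Schur positivity to these
chains.
Blasiak~\cite{Bl} has since shown that local axioms of this kind need not force Schur
positivity, and a positive rule for the $c^w_{u,\lambda}$ is still an open
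problem~\cite{Yu}.

The known rules restrict either $\lambda$ or $u$.
For arbitrary $u$, there are rules for hooks~\cite{So}, for a few further
shapes~\cite{MPP}, and for two rows~\cite{Yu}.
For arbitrary $\lambda$, there are rules when $u$ has no descents on one side of
$k$~\cite{Ko,KY,Le,Hu}.
The almost separated puzzles of Knutson and Zinn-Justin~\cite{KZ3} allow one descent on
that side.
There are also rules when $u$ is Grassmannian~\cite{PS}, and when $u$ is inverse
Grassmannian and $\lambda$ is a rectangle~\cite{Wy,PW,CFXY}.

We give a rule in which $\lambda$, $k$, and $w$ are arbitrary and $u$ may have any number
of descents on both sides of $k$.
Say that $u$ has a \demph{split $2143$} if there are positions
\begin{equation}\label{Eq:split}
   i_1<i_2\leq k<j_1<j_2\qquad\mbox{with}\qquad u(i_2)<u(i_1)<u(j_2)<u(j_1)\,.
\end{equation}
When $u$ has no split $2143$, we show that $c^w_{u,\lambda}$ counts pairs made of a Bruhat
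chain and an Edelman--Greene tableau.
This includes every vexillary ($2143$-avoiding) permutation $u$, for all $k$ at once, a
case which to our knowledge was open.
It also includes every $u$ with no descents on one side of $k$.
By duality we obtain a rule for all $u$ whenever $w$ avoids $3412$.
We do not solve the general problem.
Corollary~\ref{C:pairs} gives the precise range of the method.

The proof has three steps.
First we sort the two halves of $u$ by descent cycling~\cite{Kn}.
Next we factor the resulting Schubert class into Pieri classes and the class of one simple
incidence condition, $W\subset\Delta\subset W'$.
Combining divided differences with the Pieri formula is a known device for separated
descents~\cite{Sa}; the new point is that it can be used at both ends of the flag
simultaneously.
Finally, the Richardson varieties for this incidence condition project to subvarieties of
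the Grassmannian which, after some coordinates are reversed, are cut out by rank conditions
on intervals.
Varieties of that kind were studied in~\cite{BC,KLS}, and their classes are Stanley symmetric
functions~\cite{KLS,Pa}.
A related link with inverse Grassmannian permutations appears in~\cite{CFXY}.
We prove the statement that we need from Fulton's theorem on matrix Schubert varieties.

Section~\ref{S:one} recalls the necessary background and states the rule
(Theorem~\ref{Th:Main}).
Section~\ref{S:two} proves the factorization (Lemma~\ref{L:factor}) and computes the
projected classes (Proposition~\ref{P:core}).
Together they give an identity of symmetric functions (Theorem~\ref{Th:Stanley}) from which
the rule follows.

\section{Pieri chains, reduced tableaux, and Schubert coefficients}\label{S:one}

Fix integers $1\leq k<n$.
We write permutations in one-line notation and compose them as functions, so that $ws_i$ is
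$w$ with its entries in positions $i$ and $i{+}1$ exchanged.
The longest permutation is $w_0$.

\subsection{Schubert polynomials}
We refer to~\cite{Mac} for the facts in this subsection.
The divided difference $\partial_i$ sends $\frakS_w$ to $\frakS_{ws_i}$ if $w$ has a
descent at $i$, and to $0$ otherwise.
It commutes with multiplication by polynomials symmetric in $x_i$ and $x_{i+1}$.
A reduced word $\sigma=s_{i_1}\dotsb s_{i_p}$ defines
$\partial_\sigma:=\partial_{i_1}\dotsb\partial_{i_p}$, and
$\partial_\sigma\frakS_{w\sigma}=\frakS_w$ when $\ell(w\sigma)=\ell(w)+\ell(\sigma)$.

Let $I_n\subset\Z[x_1,\dotsc,x_n]$ be the ideal generated by the homogeneous symmetric
polynomials of positive degree.
The $\frakS_w$ with $w\in S_n$ form a basis of the quotient by $I_n$, and all other
Schubert polynomials in these variables lie in $I_n$.
Write $\langle f,w\rangle$ for the coefficient of $\frakS_w$ in $f$.
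For $w,\sigma\in S_n$,
\begin{equation}\label{Eq:adjoint}
   \langle\partial_\sigma f,w\rangle\ =\
   \begin{cases}
     \langle f,w\sigma\rangle&\mbox{if }\ell(w\sigma)=\ell(w)+\ell(\sigma),\\
     0&\mbox{otherwise.}
   \end{cases}
\end{equation}

We abbreviate $s_\lambda(x_1,\dotsc,x_k)$ by $s_\lambda$ when it multiplies a Schubert
polynomial, so that $c^w_{u,\lambda}=\langle\frakS_u s_\lambda,w\rangle$.
For $u,w\in S_n$ this vanishes unless $\lambda$ fits in the rectangle with $k$ rows and
$n{-}k$ columns, which we assume from now on.
The complement of $\lambda$ in this rectangle is
$\lambda^\vee:=(n{-}k{-}\lambda_k,\dotsc,n{-}k{-}\lambda_1)$.

We use three standard identities.
\begin{enumerate}
 \item[(S1)] If the code of $v$ is a partition $\alpha$, then $\frakS_v=x^\alpha$.
 \item[(S2)] Let $n=d+t$, $v'\in S_d$, and $v''\in S_t$.
   If $v$ is the permutation with entries
   $t{+}v'(1),\dotsc,t{+}v'(d),v''(1),\dotsc,v''(t)$, then
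   \[
     \frakS_v\ =\ (x_1\dotsb x_d)^t\,\frakS_{v'}(x_1,\dotsc,x_d)\,
                  \frakS_{v''}(x_{d+1},\dotsc,x_n)\,.
   \]
 \item[(S3)] For $v\in S_t$, we have
   $\frakS_v(x_1,\dotsc,x_t)\equiv\frakS_{w_0vw_0}(-x_t,\dotsc,-x_1)$ modulo $I_t$.
\end{enumerate}
Identities (S2) and (S3) follow from the case of longest permutations by applying divided
differences.

\subsection{The Pieri formula}
A \demph{$j$-cover} replaces $y$ by a permutation of length $\ell(y){+}1$ obtained by
exchanging one of the first $j$ entries of $y$ with an entry after position $j$.
Its \demph{label} is the larger of the two entries exchanged.
A \demph{$j$-chain} is a sequence of $j$-covers, and it is \demph{increasing} or
\demph{decreasing} if its labels are.

The Pieri formula~\cite{So,BS98} states that $\frakS_y\cdot h_p(x_1,\dotsc,x_j)$ is the sum
of $\frakS_w$ over all increasing $j$-chains of length $p$ starting at $y$, where $w$ is
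the end of the chain.
The same holds for $e_p(x_1,\dotsc,x_j)$ with decreasing chains.

\begin{definition}
 Let $\alpha$ and $\beta$ be partitions with fewer than $n$ rows.
 Let their column lengths be $a_1\geq a_2\geq\dotsb$ and $b_1\geq b_2\geq\dotsb$.
 An \demph{$(\alpha,\beta)$-chain} is the concatenation of a decreasing $a_i$-chain of
 length $a_i$ for each $i=1,\dotsc,\alpha_1$, followed by an increasing $(n{-}b_i)$-chain
 of length $b_i$ for each $i=1,\dotsc,\beta_1$.
\end{definition}

Set $\bar x^\beta:=(-x_n)^{\beta_1}(-x_{n-1})^{\beta_2}\dotsb$.
We have $x_1\dotsb x_a=e_a(x_1,\dotsc,x_a)$, and
$(-x_n)\dotsb(-x_{n-b+1})\equiv h_b(x_1,\dotsc,x_{n-b})$ modulo $I_n$.
The Pieri formula therefore gives, for $y,w\in S_n$,
\begin{equation}\label{Eq:chains}
   \langle x^\alpha\bar x^\beta\frakS_y,w\rangle\ =\
   \#\{(\alpha,\beta)\mbox{-chains from $y$ to $w$}\}\,.
\end{equation}

\subsection{Stanley symmetric functions}
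A \demph{decreasing factorization} of a permutation $\pi$ is an expression
$\pi=v_1v_2\dotsb$ with $\ell(\pi)=\sum_i\ell(v_i)$ in which each $v_i$ has a strictly
decreasing (possibly empty) reduced word.
The Stanley symmetric function~\cite{St84} is
\[
   F_\pi\ :=\ \sum x_1^{\ell(v_1)}x_2^{\ell(v_2)}\dotsb,
\]
summed over all decreasing factorizations of $\pi$.
Restricting the sum to those in which every letter of $v_i$ is at least $i$ gives
$\frakS_\pi$~\cite{BJS}.

\begin{lemma}\label{L:truncate}
 If $\pi(1)<\dotsb<\pi(k)$, then
 $\frakS_\pi(x_1,\dotsc,x_k,0,0,\dotsc)=F_\pi(x_1,\dotsc,x_k)$.
\end{lemma}

\begin{proof}
 We show that in any decreasing factorization $\pi=v_1\dotsb v_k$, the letters of $v_i$
 are at least $i$.
 If $v_k$ is not the identity, then its last letter is its smallest and is a descent of
 $\pi$, hence is at least $k$.
 In either case $v_k$ fixes $1,\dotsc,k{-}1$.
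 Thus $v_1\dotsb v_{k-1}$ is increasing on these positions, and induction on $k$ applies.
\end{proof}

A \demph{reduced tableau for $\pi$} is a filling of a Young diagram that increases strictly
along rows and columns and whose reading word is a reduced word for $\pi$.
Here each row is read from its largest entry to its smallest, starting with the longest
row.
By the theorem of Edelman and Greene~\cite{EG},
\begin{equation}\label{Eq:EG}
   F_\pi\ =\ \sum_T s_{\mathrm{shape}(T)}\,,
\end{equation}
the sum over the reduced tableaux for $\pi$.

\subsection{Thresholds}
Call $u(1),\dotsc,u(k)$ the \demph{left} entries of $u\in S_n$ and the others its
\demph{right} entries.
Given $t\in\{0,\dotsc,n\}$, call a value \demph{small} if it is at most $t$ and
\demph{large} otherwise.
We say that $t$ is a \demph{threshold} for $u$ if the small left entries of $u$ appear in
increasing order and so do the large right entries.

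\begin{lemma}\label{L:threshold}
 A permutation has a threshold if and only if it has no split $2143$.
\end{lemma}

\begin{proof}
 Let $p$ be the least left entry that is followed by a smaller left entry, or $n{+}1$ if
 there is none.
 Let $q$ be the greatest right entry that is preceded by a larger right entry, or $0$ if
 there is none.
 Then $t$ is a threshold exactly when $q\leq t<p$.
 As $p\neq q$, there is no threshold exactly when $p<q$, and this is
 condition~\eqref{Eq:split}.
\end{proof}

Fix a threshold $t$ for $u$ and put $d:=n-t$.
Let $r$ be the number of large left entries and $s$ the number of small right entries.
Counting the small left entries in two ways gives
\begin{equation}\label{Eq:count}
   k-r\ =\ t-s\,.
\end{equation}
Rearrange each half of $u$ to form
\[
   u^+\ :=\ [\,\mbox{large left}\downarrow,\ \mbox{small left}\uparrow\ \mid\
             \mbox{large right}\uparrow,\ \mbox{small right}\downarrow\,]\,,
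\]
where $\uparrow$ and $\downarrow$ mean increasing and decreasing order.
Define partitions $\alpha$ and $\beta$ by
\[
   \alpha_i\ :=\ u^+(i)-t-1\quad(1\leq i\leq r)\,,\qquad
   \beta_j\ :=\ t-u^+(n{+}1{-}j)\quad(1\leq j\leq s)\,.
\]

\subsection{The rule}
Cut a permutation $y\in S_n$ after positions $r$, $k$, and $n{-}s$ into four blocks, some
of which may be empty.
Let $A,B,C,D$ be the sets of entries of these blocks, from left to right.
We call $y$ \demph{admissible} if each block is increasing, all elements of $A$ are large,
and all elements of $D$ are small.

Suppose that $y$ is admissible.
Write $B_-,C_-$ for the sets of small elements of $B,C$ and $B_+,C_+$ for their sets of
large elements.
Since $k-r=|B_-|+|B_+|$ and $t-s=|B_-|+|C_-|$, equation~\eqref{Eq:count} shows that $B_+$
and $C_-$ have the same size, which we call $m$.
Then $|C_+|=d-r-m$.
For a set $S$ of small values, let $S^*:=\{n{+}1{-}i\mid i\in S\}$.

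\begin{definition}\label{D:pi}
 For admissible $y$, the permutation $\pi(y)\in S_{n+r}$ is the concatenation of three
 words.
 \begin{enumerate}
  \item The first has length $k$.
    It is $1,\dotsc,r{+}m$ followed by $B_-^*$ in increasing order.
  \item The second has $d$ places, indexed by $t{+}1,\dotsc,n$.
    The places in $C_+$ receive $r{+}m{+}1,\dotsc,d$, those in $B_+$ receive $C_-^*$, and
    those in $A$ receive $n{+}1,\dotsc,n{+}r$.
    Each of these three sets is entered in increasing order.
  \item The third has length $s$.
    It is $D^*$ in increasing order.
 \end{enumerate}
\end{definition}

\begin{theorem}\label{Th:Main}
 Let $u,w\in S_n$, where $u$ has no split $2143$.
 Choose a threshold for $u$, and set $w^+:=wu^{-1}u^+$.
 If $\ell(w^+)-\ell(u^+)\neq\ell(w)-\ell(u)$, then $c^w_{u,\lambda}=0$.
 Otherwise, $c^w_{u,\lambda}$ is the number of pairs $(\gamma,T)$ in which
 \begin{enumerate}
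  \item[(i)] $\gamma$ is an $(\alpha,\beta)$-chain from some admissible $y$ to $w^+$, and
  \item[(ii)] $T$ is a reduced tableau for $\pi(y)$ of shape $\lambda^\vee$.
 \end{enumerate}
\end{theorem}

This is a consequence of Theorem~\ref{Th:Stanley} below.
Appending fixed points to $u$ creates no split $2143$, so letting $n$ grow gives the entire
expansion of $\frakS_us_\lambda$.
A pair $(\gamma,T)$ has size polynomial in $n$, and conditions (i) and (ii) can be checked
in polynomial time.
These coefficients are therefore in $\#\mathrm{P}$ unconditionally.

\begin{example}
 Let $n=6$, $k=3$, $u=513462$, and $w=624351$.
 With the threshold $t=3$ we have $r=s=1$, $u^+=u$, $w^+=w$, and $\alpha=\beta=(1)$.
 An $(\alpha,\beta)$-chain is a $1$-cover followed by a $5$-cover.
 Four such chains end at $w$ and start at an admissible permutation.
 \[
  \begin{array}{c|c|c|c}
    \mbox{chain starting at }y&\pi(y)&F_{\pi(y)}&\lambda\\\hline
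    426153\to624153\to624351&1257364&s_{(3,2,1)}&(2,1)\\
    524163\to624153\to624351&1256734&s_{(2,2,2)}&(1,1,1)\\
    416352\to614352\to624351&1267345&s_{(3,3)}&(3)\\
    514362\to614352\to624351&1264735&s_{(3,2,1)}&(2,1)
  \end{array}
 \]
 Thus $c^w_{u,(2,1)}=2$ and $c^w_{u,(3)}=c^w_{u,(1,1,1)}=1$.
 As a check, $wu^{-1}=(12)(34)(56)$, and these three transpositions may be applied in any
 order as $3$-covers.
 The resulting six chains have generating function
 $s_{(1)}^3=s_{(3)}+2s_{(2,1)}+s_{(1,1,1)}$.
\end{example}

\begin{remark}
 The threshold $t=0$ is available exactly when $u$ has no descent after $k$, which is
 Kogan's case~\cite{Ko}, and $t=n$ gives its mirror image.
 Other thresholds permit many descents on both sides.
 For instance, when $k=4$ the vexillary permutation $86135742$ has threshold $4$ and
 descents at $1,2,6,7$.
 In general, the large left entries and the small right entries may come in any order, so
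 $u$ need not be vexillary.
\end{remark}

\section{A sum of Stanley symmetric functions}\label{S:two}

Throughout this section $t$ is a threshold for $u$, and $d,r,s,u^+,\alpha,\beta$ are as in
Section~\ref{S:one}.

\subsection{Sorting}

\begin{lemma}\label{L:sort}
 We have $c^w_{u,\lambda}=c^{w^+}_{u^+,\lambda}$ if
 $\ell(w^+)-\ell(u^+)=\ell(w)-\ell(u)$, and $c^w_{u,\lambda}=0$ otherwise.
\end{lemma}

\begin{proof}
 Write $u^+=u\sigma$, so that $\sigma\in S_k\times S_{n-k}$ and $w^+=w\sigma$.
 Two left entries form an inversion of $u^+$ unless both are small, and two right entries
 form one unless both are large.
 Since $t$ is a threshold, every pair of values inverted in $u$ is inverted in $u^+$.
 Hence $\ell(u^+)=\ell(u)+\ell(\sigma)$ and $\frakS_u=\partial_\sigma\frakS_{u^+}$.
 The operator $\partial_\sigma$ does not involve $\partial_k$, so it commutes with
 multiplication by $s_\lambda$.
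 Thus $\frakS_us_\lambda=\partial_\sigma(\frakS_{u^+}s_\lambda)$, and the lemma follows
 from~\eqref{Eq:adjoint}.
\end{proof}

\subsection{Factoring out the Pieri classes}
Consider the permutation
\[
   z\ :=\ [\,t{+}1,\dotsc,t{+}r,\ \ 1,\dotsc,t{-}s\ \mid\
            t{+}r{+}1,\dotsc,n,\ \ t{-}s{+}1,\dotsc,t\,]\,.
\]
By~\eqref{Eq:count}, its four runs have the same lengths as the four runs in the definition
of $u^+$.

\begin{lemma}\label{L:factor}
 $\frakS_{u^+}\equiv x^\alpha\,\bar x^\beta\,\frakS_z$ modulo $I_n$.
\end{lemma}

\begin{proof}
 Let $\tau$ be the permutation of the positions $r{+}1,\dotsc,n{-}s$ that exchanges the
 second and third runs, keeping the order within each.
 In both $u^+$ and $z$, the second run is small and the third is large.
 Therefore $\ell(u^+\tau)=\ell(u^+)+\ell(\tau)$ and $\ell(z\tau)=\ell(z)+\ell(\tau)$.
 As $z\tau=[t{+}1,\dotsc,n,1,\dotsc,t]$, we get from (S1) that
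 \begin{equation}\label{Eq:z}
    \frakS_z\ =\ \partial_\tau\,(x_1\dotsb x_d)^t\,.
 \end{equation}

 The permutation $u^+\tau$ lists all large values before all small ones, so it has the form
 in (S2).
 Here $v'\in S_d$ has first entries $\alpha_1{+}1>\dotsb>\alpha_r{+}1$ and is increasing
 after position $r$.
 Its code is $\alpha$, so $\frakS_{v'}=x^\alpha$.
 In the same way, $w_0v''w_0\in S_t$ has first entries
 $\beta_1{+}1>\dotsb>\beta_s{+}1$ and is increasing after position $s$, so its code is
 $\beta$.
 By (S1) and (S3),
 \[
    \frakS_{v''}(x_{d+1},\dotsc,x_n)\ \equiv\ \bar x^\beta
 \]
 modulo the ideal generated by the homogeneous symmetric polynomials $g$ of positive degree
 in $x_{d+1},\dotsc,x_n$.

 For such $g$, the product $(x_1\dotsb x_d)^t g$ is invariant under $S_d\times S_t$.
 Modulo $I_n$ it is thus a combination of the $\frakS_v$ where $v\in S_n$ has no descent
 other than $d$.
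 These have degree at most $dt$, so the product lies in $I_n$.
 Identity (S2) now yields
 \[
    \frakS_{u^+\tau}\ \equiv\ x^\alpha\,\bar x^\beta\,(x_1\dotsb x_d)^t\pmod{I_n}\,.
 \]
 Apply $\partial_\tau$.
 It preserves $I_n$, and it commutes with multiplication by $x^\alpha\bar x^\beta$, which
 involves none of $x_{r+1},\dotsc,x_{n-s}$.
 The lemma follows from~\eqref{Eq:z}.
\end{proof}

\subsection{A projected Richardson variety}
It remains to multiply $\frakS_z$ by a Schur polynomial.

\begin{proposition}\label{P:core}
 Let $y\in S_n$.
 If $y$ is admissible, then $c^y_{z,\lambda}$ is the coefficient of $s_{\lambda^\vee}$ in
 $F_{\pi(y)}$.
 Otherwise $c^y_{z,\lambda}=0$.
\end{proposition}

We use two results from geometry.
The first concerns a Schubert variety and an opposite Schubert variety in a complex partial
flag manifold.
If their intersection is not empty, then it is reduced and irreducible, it represents the
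product of their classes, and the intersection of their open cells is dense in
it~\cite{Ri,Br}.

The second concerns matrix Schubert varieties~\cite{Fu,KM}.
Let $\pi$ be a permutation whose descents lie in $[p_0,N]$ and whose inverse has its
descents in $[q_0,n]$.
Set $\rho_\pi(p,q):=\#\{a\leq p\mid\pi(a)\leq q\}$.
Let $\overline X_\pi$ be the variety of $N\times n$ matrices whose northwest $p\times q$
submatrix has rank at most $\rho_\pi(p,q)$ for all $p_0\leq p\leq N$ and $q_0\leq q\leq n$.
Then $\overline X_\pi$ is irreducible of codimension $\ell(\pi)$, and all these rank bounds
are attained on a dense open subset.
Its equivariant class for the torus scaling the rows is $\frakS_\pi(x_1,\dotsc,x_N)$.

\begin{proof}[Proof of Proposition~\ref{P:core}]
 The product $\frakS_zs_\lambda$ is symmetric in each of the four blocks of variables
 determined by $r,k,n{-}s$.
 Hence $c^y_{z,\lambda}=0$ unless the four blocks $A,B,C,D$ of $y$ are increasing, which we
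 now assume.

 \emph{Step 1: projection to the Grassmannian.}
 Let $\be_1,\dotsc,\be_n$ be the standard basis of $\C^n$, and put
 \[
    E_j\ :=\ \langle\be_1,\dotsc,\be_j\rangle\,,\qquad
    \Delta\ :=\ \langle\be_{t+1},\dotsc,\be_n\rangle\,.
 \]
 For a subspace $U$, let $J(U):=\{j\mid U\cap E_j\neq U\cap E_{j-1}\}$.
 We work in the manifold of flags $W\subset V\subset W'$ with dimensions $r,k,n{-}s$.
 The Schubert cell $X^\circ_y$ is defined by
 \[
    J(W)=A\,,\qquad J(V)=A\cup B\,,\qquad J(W')=A\cup B\cup C\,.
 \]
 Integration over its closure $X_y$ extracts the coefficient of $\frakS_y$.

 The locus $\{W\subset\Delta\subset W'\}$ is closed, irreducible, and stable under the
 opposite Borel subgroup.
 Its general point lies in the opposite cell of $z$, so it is the opposite Schubert variety
 $X^z$, with class $\frakS_z$.
 On that cell, $V\cap\Delta=W$ and $V+\Delta=W'$.
 Let $R:=X_y\cap X^z$, so that $c^y_{z,\lambda}=\int_R s_\lambda$.

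 If $R\neq\emptyset$, then it meets $X^\circ_y$.
 At a common point, $W\subset\Delta$ forces all elements of $A$ to be large, and
 $\Delta\subset W'$ forces all elements of $D$ to be small.
 This proves the second assertion.

 Suppose now that $y$ is admissible.
 The open subset of $R\cap X^\circ_y$ where $\dim V\cap\Delta=r$ is dense in $R$.
 The projection $(W,V,W')\mapsto V$ maps it bijectively onto the set
 $\Omega\subset\Gr(k,n)$ defined by
 \[
    J(V\cap\Delta)=A\,,\qquad J(V)=A\cup B\,,\qquad J(V+\Delta)=A\cup B\cup C\,.
 \]
 We will see that $\Omega$ is not empty.
 It is then irreducible, $R$ maps birationally onto its closure, and
 \begin{equation}\label{Eq:integral}
    c^y_{z,\lambda}\ =\ \int_{\Gr(k,n)}[\overline\Omega]\cdot s_\lambda\,.
 \end{equation}

 \emph{Step 2: the general point of $\Omega$.}
 For $0\leq i\leq t\leq j\leq n$, define
 \[
    E_{ij}\ :=\ \langle\be_1,\dotsc,\be_i,\ \be_{t+1},\dotsc,\be_j\rangle\,,\qquad
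    \kappa_V(i,j)\ :=\ \dim V\cap E_{ij}\,.
 \]
 For a set $S$ of integers, let $S(i)$ be the number of its elements that are at most $i$.
 We have $E_{it}=E_i$, $E_{tj}=E_j$, $E_{0j}=E_j\cap\Delta$, and $E_{in}=E_i+\Delta$.
 Projection along $\Delta$ maps $V\cap E_{in}$ onto $(V{+}\Delta)\cap E_i$ with kernel
 $V\cap\Delta$.
 Therefore $V\in\Omega$ if and only if, for all $i$ and $j$,
 \begin{equation}\label{Eq:boundary}
  \begin{aligned}
    \kappa_V(i,t)&=B_-(i)\,,&\qquad \kappa_V(i,n)&=r+B_-(i)+C_-(i)\,,\\
    \kappa_V(0,j)&=A(j)\,,&\qquad   \kappa_V(t,j)&=|B_-|+A(j)+B_+(j)\,.
  \end{aligned}
 \end{equation}
 Since $E_{ij}=E_{it}\oplus E_{0j}=E_{in}\cap E_{tj}$, every $V\in\Gr(k,n)$ satisfies
 \[
    \kappa_V(i,j)\ \geq\ \max\bigl\{\kappa_V(i,t)+\kappa_V(0,j)\,,\
                              \kappa_V(i,n)+\kappa_V(t,j)-k\bigr\}\,.
 \]
 For $V\in\Omega$, we use~\eqref{Eq:boundary} and $k=r+|B_-|+m$ to see that the right side
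 equals
 \[
    \kappa(i,j)\ :=\ B_-(i)+A(j)+\max\{0,\ C_-(i)+B_+(j)-m\}\,.
 \]
 The function $\kappa$ itself has the boundary values~\eqref{Eq:boundary}.
 Thus $\Omega^\circ:=\{V\mid\kappa_V=\kappa\}$ is contained in $\Omega$, and it is open in
 $\Omega$ by semicontinuity.

 Write $C_-=\{c_1<\dotsb<c_m\}$ and $B_+=\{b_1<\dotsb<b_m\}$.
 Let $V_0$ be spanned by the $\be_a$ for $a\in A\cup B_-$ and by the vectors
 $\be_{c_{m+1-p}}+\be_{b_p}$ for $p=1,\dotsc,m$.
 These $k$ vectors have disjoint supports, and
 \begin{equation}\label{Eq:pairs}
    \#\{p\mid c_{m+1-p}\leq i\mbox{ and }b_p\leq j\}\ =\
    \max\{0,\ C_-(i)+B_+(j)-m\}\,.
 \end{equation}
 Hence $V_0\in\Omega^\circ$.
 It follows that $\Omega$ is not empty and that $\Omega^\circ$ is dense in it.

 \emph{Step 3: a matrix Schubert variety.}
 Given a $k\times n$ matrix $M$, append the rows $\be_{t+1},\dotsc,\be_n$, and then arrange
 the columns in the order
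 \[
    t{+}1,\,t{+}2,\,\dotsc,\,n,\ \ t,\,t{-}1,\,\dotsc,\,1\,.
 \]
 Call the resulting $(k{+}d)\times n$ matrix $\widehat M$.
 Its last $d$ rows are $(\mathrm{Id}_d\ \ 0)$.
 Suppose that $M$ has rank $k$ and row span $V$.
 The northwest submatrix of $\widehat M$ with $k{+}j{-}t$ rows and $n{-}i$ columns
 represents the addition map $V\oplus E_{0j}\to\C^n/E_i$.
 The kernel of this map is isomorphic to $V\cap E_{ij}$, so the submatrix has rank
 $k+j-t-\kappa_V(i,j)$.

 Let $\pi:=\pi(y)$.
 We count the entries exceeding $n{-}i$ among its first $k{+}j{-}t$ entries.
 As $n-i\geq d$, none of $1,\dotsc,d$ is counted.
 The first word of Definition~\ref{D:pi} contributes $B_-(i)$, and the places in $A$
 contribute $A(j)$.
 The place $b_p$ holds $n+1-c_{m+1-p}$, so the places in $B_+$ contribute the
 number~\eqref{Eq:pairs}.
 Therefore
 \begin{equation}\label{Eq:ranks}
    \rho_\pi(k{+}j{-}t,\ n{-}i)\ =\ k+j-t-\kappa(i,j)\,.
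 \end{equation}

 The first and third words of $\pi$ are increasing, so the descents of $\pi$ lie in
 $[k,k{+}d]$.
 The values $1,\dotsc,d$ appear in $\pi$ in increasing order, as do the values exceeding
 $n$, so the descents of $\pi^{-1}$ lie in $[d,n]$.
 We may thus form $\overline X_\pi$ with $N=k{+}d$, $p_0=k$, and $q_0=d$.
 By~\eqref{Eq:ranks}, a matrix $M$ of rank $k$ has its row span in $\Omega^\circ$ exactly
 when $\widehat M$ attains all the rank bounds that define $\overline X_\pi$.

 \emph{Step 4: the class of $\overline\Omega$.}
 Let $P$ be the group of $n\times n$ matrices
 $g=\left(\begin{smallmatrix}g_1&g_2\\0&\mathrm{Id}_t\end{smallmatrix}\right)$ with
 $g_1\in GL_d$.
 Right multiplication by $P$ preserves the ranks of northwest submatrices having at least
 $d$ columns, so it preserves $\overline X_\pi$.
 The last $d$ rows of $\widehat Mg$ are $(g_1\ \ g_2)$.
 Hence $(M,g)\mapsto\widehat Mg$ is an isomorphism onto the open set of matrices whose
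 southwest $d\times d$ block is invertible.
 It commutes with the action of $GL_k$ on the first $k$ rows.

 This isomorphism identifies an open subset of $\overline X_\pi$ with $Y\times P$, where
 $Y$ is the scheme-theoretic inverse image of $\overline X_\pi$ under $M\mapsto\widehat M$.
 As $\Omega^\circ\neq\emptyset$, the scheme $Y$ is not empty.
 It is therefore reduced and irreducible of codimension $\ell(\pi)$, and its
 $GL_k$-equivariant class is the restriction of that of $\overline X_\pi$, namely
 \[
    \frakS_\pi(x_1,\dotsc,x_k,0,\dotsc,0)\ =\ F_\pi(x_1,\dotsc,x_k)\,.
 \]
 The equality is Lemma~\ref{L:truncate}.

 By Step~3, the matrices of rank $k$ with row span in $\Omega^\circ$ form a nonempty open
 subset of $Y$.
 Restrict to matrices of rank $k$ and take the quotient by $GL_k$.
 This gives
 \[
    [\overline\Omega]\ =\ F_\pi(x_1,\dotsc,x_k)\quad\mbox{in }H^*(\Gr(k,n))\,,
 \]
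 where $x_1,\dotsc,x_k$ are the Chern roots of the dual of the tautological bundle.
 In this ring, $\int s_\mu s_\lambda$ equals $1$ if $\mu=\lambda^\vee$ and $0$ for every
 other partition $\mu$.
 The proposition now follows from~\eqref{Eq:integral}.
\end{proof}

\begin{remark}
 The numbers $c^y_{z,\lambda}$ are structure constants of a three-step flag manifold, so
 they are also counted by the puzzles of~\cite{KZ1}.
 Proposition~\ref{P:core} shows that each is a single Edelman--Greene coefficient.
\end{remark}

\subsection{Proof of the rule}

\begin{theorem}\label{Th:Stanley}
 Suppose that $\ell(w^+)-\ell(u^+)=\ell(w)-\ell(u)$.
 Modulo Schur functions whose shapes do not fit in the $k\times(n{-}k)$ rectangle,
 \[
    \sum_\lambda c^w_{u,\lambda}\,s_{\lambda^\vee}\ \equiv\
    \sum_\gamma F_{\pi(y_\gamma)}\,,
 \]
 where $\gamma$ runs over the $(\alpha,\beta)$-chains that end at $w^+$ and start at an
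 admissible permutation $y_\gamma$.
\end{theorem}

\begin{proof}
 By Lemmas~\ref{L:sort} and~\ref{L:factor},
 \[
    c^w_{u,\lambda}\ =\ \langle x^\alpha\bar x^\beta\,\frakS_z\,s_\lambda,\ w^+\rangle
    \ =\ \sum_{y\in S_n}c^y_{z,\lambda}\,
         \langle x^\alpha\bar x^\beta\,\frakS_y,\ w^+\rangle\,.
 \]
 Evaluate the first factor of each term by Proposition~\ref{P:core} and the second
 by~\eqref{Eq:chains}.
\end{proof}

Expanding each $F_{\pi(y_\gamma)}$ by~\eqref{Eq:EG} gives the count in
Theorem~\ref{Th:Main}, and the vanishing statement there is part of Lemma~\ref{L:sort}.
This completes the proof of Theorem~\ref{Th:Main}.

\subsection{The range of the rule}
A split $2143$ in $u$ is harmless if $w$ shares one of its two inversions.

\begin{corollary}\label{C:pairs}
 Let $u,w\in S_n$.
 There is a positive rule, checkable in polynomial time, for all the coefficients
 $c^w_{u,\lambda}$ in each of the following cases.
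 \begin{enumerate}
  \item Every occurrence~\eqref{Eq:split} of a split $2143$ in $u$ has $w(i_1)>w(i_2)$ or
        $w(j_1)>w(j_2)$.
  \item The pair $(w_0w,w_0u)$ satisfies {\rm (1)} in place of $(u,w)$.
 \end{enumerate}
 In particular, there is such a rule for every $k$ if $u$ avoids $2143$ or $w$ avoids
 $3412$.
\end{corollary}

\begin{proof}
 Suppose that $i\neq k$ is a descent of $w$.
 By~\eqref{Eq:adjoint}, we have
 $c^w_{u,\lambda}=\langle s_\lambda\,\partial_i\frakS_u,\,ws_i\rangle$.
 This is $0$ if $i$ is not a descent of $u$, and it is $c^{ws_i}_{us_i,\lambda}$ if it is.
 Repeat this step, always with the least available $i$.
 Either the coefficients vanish, or we reach a pair $(\bar u,\bar w)$ with the same
 coefficients in which $\bar w$ has no descent other than $k$.

 Regard the process as permuting the pairs $(u(a),w(a))$.
 Two pairs on the same side of $k$ are exchanged exactly when they form an inversion of
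 $w$, and each exchange removes an inversion of $u$.
 Thus two pairs on the same side form an inversion of $\bar u$ exactly when they formed an
 inversion of $u$ and not of $w$.
 In case (1), it follows that $\bar u$ has no split $2143$, and we apply
 Theorem~\ref{Th:Main} to $(\bar u,\bar w)$.

 Case (2) follows from the symmetry $c^w_{u,\lambda}=c^{w_0u}_{w_0w,\lambda}$, which is
 Poincar\'e duality.
 For the last statement, note that $w_0w$ avoids $2143$ exactly when $w$ avoids $3412$.
\end{proof}

For other pairs the argument stops at the sorting step.
Without a threshold there is no single subspace $\Delta$ that separates the conditions on
the part of the flag below $V$ from those on the part above it, and we do not know a
replacement for Lemma~\ref{L:factor}.

\begin{thebibliography}{99}

\bibitem{ABS} S.~Assaf, N.~Bergeron, and F.~Sottile, \emph{A combinatorial proof that
 Schubert vs.\ Schur coefficients are nonnegative}, arXiv:1405.2603.

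\bibitem{BS98} N.~Bergeron and F.~Sottile, \emph{Schubert polynomials, the Bruhat order,
 and the geometry of flag manifolds}, Duke Math.\ J.\ \textbf{95} (1998), 373--423.

\bibitem{BS02} N.~Bergeron and F.~Sottile, \emph{Skew Schubert functions and the Pieri
 formula for flag manifolds}, Trans.\ Amer.\ Math.\ Soc.\ \textbf{354} (2002), 651--673.

\bibitem{BC} S.~Billey and I.~Coskun, \emph{Singularities of generalized Richardson
 varieties}, Comm.\ Algebra \textbf{40} (2012).

\bibitem{BJS} S.~Billey, W.~Jockusch, and R.~Stanley, \emph{Some combinatorial properties
 of Schubert polynomials}, J.\ Algebraic Combin.\ \textbf{2} (1993), 345--374.

\bibitem{Bl} J.~Blasiak, \emph{What makes a $D_0$ graph Schur positive?}, J.\ Algebraic
 Combin.\ \textbf{44} (2016).

\bibitem{Br} M.~Brion, \emph{Lectures on the geometry of flag varieties}, in Topics in
 cohomological studies of algebraic varieties, Birkh\"auser, 2005, 33--85.

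\bibitem{CFXY} Y.~Chen, N.~Fan, R.~Xiong, and M.~Yao, \emph{Equivariant Schubert calculus
 for inverse Grassmannian permutations}, arXiv:2607.16797.

\bibitem{EG} P.~Edelman and C.~Greene, \emph{Balanced tableaux}, Adv.\ Math.\ \textbf{63}
 (1987), 42--99.

\bibitem{Fu} W.~Fulton, \emph{Flags, Schubert polynomials, degeneracy loci, and
 determinantal formulas}, Duke Math.\ J.\ \textbf{65} (1992), 381--420.

\bibitem{HY} R.~Hodges and H.~Yin, \emph{A Schubert sandwich: $\#\mathrm{P}$-hardness and
 conditional completeness}, arXiv:2612.11453.

\bibitem{Hu} D.~Huang, \emph{Schubert products for permutations with separated descents},
 Int.\ Math.\ Res.\ Not.\ (2023).

\bibitem{Kn} A.~Knutson, \emph{Descent-cycling in Schubert calculus}, Experiment.\ Math.\
 \textbf{10} (2001), 345--353.

\bibitem{KLS} A.~Knutson, T.~Lam, and D.~Speyer, \emph{Positroid varieties: juggling and
 geometry}, Compos.\ Math.\ \textbf{149} (2013), 1710--1752.

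\bibitem{KM} A.~Knutson and E.~Miller, \emph{Gr\"obner geometry of Schubert polynomials},
 Ann.\ of Math.\ \textbf{161} (2005), 1245--1318.

\bibitem{KY} A.~Knutson and A.~Yong, \emph{A formula for $K$-theory truncation Schubert
 calculus}, Int.\ Math.\ Res.\ Not.\ (2004).

\bibitem{KZ1} A.~Knutson and P.~Zinn-Justin, \emph{Schubert puzzles and integrability I:
 invariant trilinear forms}, arXiv:1706.10019.

\bibitem{KZ3} A.~Knutson and P.~Zinn-Justin, \emph{Schubert puzzles and integrability III:
 separated descents}, arXiv:2306.13855.

\bibitem{Ko} M.~Kogan, \emph{RC-graphs and a generalized Littlewood--Richardson rule},
 Int.\ Math.\ Res.\ Not.\ (2001), 765--782.

\bibitem{LS} A.~Lascoux and M.-P.~Sch\"utzenberger, \emph{Polyn\^omes de Schubert},
 C.\ R.\ Acad.\ Sci.\ Paris \textbf{294} (1982), 447--450.

\bibitem{Le} C.~Lenart, \emph{Growth diagrams for the Schubert multiplication},
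 J.\ Combin.\ Theory Ser.\ A \textbf{117} (2010), 842--856.

\bibitem{Mac} I.~G.~Macdonald, \emph{Notes on Schubert polynomials}, Publications du LaCIM,
 vol.~6, Montr\'eal, 1991.

\bibitem{MPP} K.~M\'esz\'aros, G.~Panova, and A.~Postnikov, \emph{Schur times Schubert via
 the Fomin--Kirillov algebra}, Electron.\ J.\ Combin.\ \textbf{21} (2014).

\bibitem{Pa} B.~Pawlowski, \emph{Cohomology classes of interval positroid varieties and a
 conjecture of Liu}, Electron.\ J.\ Combin.\ \textbf{25} (2018).

\bibitem{PW} O.~Pechenik and A.~Weigandt, \emph{An inverse Grassmannian
 Littlewood--Richardson rule and extensions}, arXiv:2202.11185.

\bibitem{PS} K.~Purbhoo and F.~Sottile, \emph{A Littlewood--Richardson rule for
 Grassmannian permutations}, arXiv:0708.1582.

\bibitem{Ri} R.~W.~Richardson, \emph{Intersections of double cosets in algebraic groups},
 Indag.\ Math.\ \textbf{3} (1992), 69--77.

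\bibitem{Sa} M.~J.~Samuel, \emph{A Molev--Sagan type formula for double Schubert
 polynomials}, J.\ Pure Appl.\ Algebra \textbf{228} (2024).

\bibitem{So} F.~Sottile, \emph{Pieri's formula for flag manifolds and Schubert
 polynomials}, Ann.\ Inst.\ Fourier \textbf{46} (1996), 89--110.

\bibitem{St84} R.~Stanley, \emph{On the number of reduced decompositions of elements of
 Coxeter groups}, European J.\ Combin.\ \textbf{5} (1984), 359--372.

\bibitem{St00} R.~Stanley, \emph{Positivity problems and conjectures in algebraic
 combinatorics}, in Mathematics: frontiers and perspectives, Amer.\ Math.\ Soc., 2000,
 295--319.

\bibitem{Wy} B.~Wyser, \emph{Schubert calculus of Richardson varieties stable under
 spherical Levi subgroups}, J.\ Algebraic Combin.\ \textbf{38} (2013), 829--850.

\bibitem{Yu} T.~Yu, \emph{Two-row Schur times Schubert via parallel classes of positroid
 varieties}, arXiv:2611.07351.

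\end{thebibliography}

\end{document}
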